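\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vfi}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\diam}{\operatorname{diam}}
\newenvironment{demo}{\par\medskip\noindent\textbf{Proof :}\ }{\hfill\rule{2mm}{2mm}\par\bigskip}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{notation}[definition]{Notation}
\newtheorem{result}[definition]{Result}

\begin{document}

\begin{center}
{\Large\bf Truncated weights and the problem of Banach and Ulam.}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

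\subsection*{Abstract}
Banach and Ulam asked in 1935 whether every compact metric space carries a finitely additive Borel probability measure which gives congruent sets the same mass. We show that the answer is no. The Cantor set, with a suitable ultrametric, has a paradoxical decomposition into ten pieces, each of them open or closed.

We also answer their second question. Whenever $2\le n<m$, some compact metric space can be partitioned both into $n$ and into $m$ congruent copies of one Borel set.

The examples are assembled from bounded truncations of an unbounded weight. Truncation also gives a positive answer to the first question for every space with a non-zero invariant weight that is locally finite outside a countable set.

\section*{Introduction.}

Two subsets of a metric space are called congruent if there is a distance preserving bijection between them. This bijection need not extend to the whole space. Problem 2 of the Scottish Book \cite{Scot}, posed by Banach and Ulam in 1935, consists of two questions about this notion.
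\begin{itemize}
\item[(a)] Does every compact metric space carry a finitely additive measure of total mass one on its Borel sets, such that congruent Borel sets have equal measure?
\item[(b)] Call a Borel set an $n$-th part of a space if the space is the disjoint union of $n$ Borel sets congruent to it. Can a set be both an $n$-th and an $m$-th part of a compact metric space, with $n\neq m$?
\end{itemize}

If one only considers isometries of the whole space, an invariant measure is obtained by averaging over the compact isometry group. Such measures can even be chosen to depend continuously on the space \cite{Ish}. For arbitrary congruences, the closest earlier results are all positive. Mycielski \cite{Myc} proved that there is always a Borel probability measure which agrees on congruent \emph{open} sets. Davies and Ostaszewski \cite{DO} solved (a) for countable compact spaces, and Bandt and Baraki \cite{BB} treated locally homogeneous spaces. The answer to (a) is also yes if some Hausdorff measure of the space is positive and finite.

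The classical paradoxes on the sphere do not bear on these questions, because their pieces cannot all be Lebesgue measurable. This includes the version of Dougherty and Foreman \cite{DF}, whose pieces have the property of Baire. The general problem is recorded as open in \cite{Scot} and \cite{TW}, and we know of no later solution. In this paper we settle both questions.

\medskip

Our truncations resemble an idea from Kustermans' work on C$^*$-valued weights \cite{Kus}, where it is credited to Verding in the scalar case. An unbounded weight is handled there through a truncating net, which cuts it down to bounded maps, and new weights with such nets are obtained as tensor products. In the present problem, unbounded invariant weights always exist (take any Hausdorff measure, or the counting measure). What matters is whether such a weight can be truncated without losing its invariance. Our setting is commutative, and no theorem of \cite{Kus} is used.

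\medskip

The first section deals with weights that can be truncated in this way. We prove that (a) has a positive answer as soon as there is a non-zero invariant weight which is locally finite outside a countable set (theorem \ref{thm.pos}). This contains the theorem of Davies and Ostaszewski, and it shows that the weights on a counterexample have to blow up along a Cantor set.

\medskip

In the second section, we take a tensor product weight and select truncations whose masses grow geometrically while their diameters tend to zero. The third section attaches them to the $b$-adic integers, along an orbit of the adding machine.

\medskip

Question (a) is answered negatively in the fourth section (theorem \ref{thm.a}). We also find that Mycielski's theorem becomes false when open sets are replaced by compact sets, and that there are star-shaped counterexamples in Hilbert space.

\medskip

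The fifth section is devoted to question (b). For $n<m$, the situation described there occurs if and only if $n\ge2$ (theorem \ref{thm.b}). In particular, a Borel set can be both a half and a third of a compact metric space. A lemma about countable spaces is proved in an appendix.

\bigskip

The following conventions are in force throughout. The set $\N$ contains $0$, and $B(x,r)$ is the open ball with centre $x$ and radius $r$. Let $X$ be a non-empty compact metric space.
\begin{itemize}
\item A \emph{partial isometry} of $X$ is a distance preserving bijection $g$ between two closed subsets of $X$. Its domain is denoted by $\dom g$. Every congruence between subsets of $X$ extends to a partial isometry between their closures.
\item A \emph{mean} on $X$ is a finitely additive function $\mu$ from the Borel sets into $[0,1]$ with $\mu(X)=1$.
\item A \emph{weight} on $X$ is a countably additive function from the Borel sets into $[0,\infty]$ which vanishes on the empty set.
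\item A mean or a weight is \emph{invariant} if it agrees on congruent Borel sets.
\end{itemize}
So question (a) asks for an invariant mean.

\section{Invariant weights and their truncating nets.}\label{sec1}

Throughout this section, $X$ is a non-empty compact metric space. We first describe the truncations which lead to an invariant mean, and then give a condition under which they exist.

\begin{notation}
Let $\vfi$ be a weight on $X$. Its singular set $F_\vfi$ consists of the points $x$ such that $\vfi(B(x,r))=\infty$ for every $r>0$.

For a partial isometry $g$ and a Borel set $K$, we put
$$\partial_gK=\{\,x\in\dom g\mid \text{exactly one of the relations } x\in K,\ gx\in K\text{ holds}\,\}.$$
\end{notation}

The set $F_\vfi$ is closed, and $\vfi$ is finite on every compact set disjoint from it.

\begin{definition}
Let $\vfi$ be a weight on $X$. A net $(K_i)$ of compact sets is truncating for $\vfi$ if $0<\vfi(K_i)<\infty$ for every $i$ and $\vfi(A\cap K_i)\to\vfi(A)$ for every Borel set $A$. We call it asymptotically invariant if moreover
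$$\vfi(\partial_gK_i)\,/\,\vfi(K_i)\to0$$
for every partial isometry $g$ of $X$.
\end{definition}

The indicator functions of the sets $K_i$ play the role of the truncating net in \cite{Kus}. The additional condition, and the next argument, are modelled on F\o lner's criterion \cite{Fol}.

\begin{result}\label{res.mean}
If an invariant weight $\vfi$ on $X$ has an asymptotically invariant truncating net, then $X$ has an invariant mean.
\end{result}
\begin{demo}
Define means $\mu_i$ by $\mu_i(A)=\vfi(A\cap K_i)/\vfi(K_i)$. Let $g$ be a partial isometry and $A\subseteq\dom g$ a Borel set. The invariance of $\vfi$ gives
$$\vfi(gA\cap K_i)=\vfi(\{x\in A\mid gx\in K_i\}).$$
Hence $|\mu_i(gA)-\mu_i(A)|\le\vfi(\partial_gK_i)/\vfi(K_i)$, which tends to $0$. By Tychonoff's theorem, $(\mu_i)$ has a cluster point for pointwise convergence on the Borel sets. This cluster point is an invariant mean.
\end{demo}

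A finite set $\cG$ of partial isometries which is closed under inverses defines a graph, in which $x$ is joined to $gx$ for $g\in\cG$ and $x\in\dom g$. The components of this graph are called the $\cG$-orbits. By proposition \ref{prop.app} in the appendix, all orbits are finite if the space is countable and compact.

\begin{proposition}\label{prop.trunc}
Let $\vfi$ be a non-zero invariant weight on $X$ which vanishes on singletons. If $F_\vfi$ is countable, then $\vfi$ has an asymptotically invariant truncating net.
\end{proposition}
\begin{demo}
Put $F=F_\vfi$, so $\vfi(F)=0$. If $F$ is empty, the constant net $X$ will do. Suppose that it is not. Fix $\vep>0$ and a finite set $\cG$ of partial isometries which is closed under inverses.

For $g\in\cG$, define
$$F_g=\{\,z\in X\mid \vfi(B(z,r)\cap\dom g)=\infty\text{ for every }r>0\,\}.$$
This is a closed subset of $F\cap\dom g$, and $g(F_g)=F_{g^{-1}}$ because $\vfi$ is invariant. So the restrictions $g|_{F_g}$ form a finite set of partial isometries of the countable compact space $F$, closed under inverses. By proposition \ref{prop.app}, they divide $F$ into finite orbits $R_1,R_2,\ldots$ (the list may be finite).

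If $z\notin F_g$, then $\vfi(B(z,r)\cap\dom g)$ is finite for small $r$. It therefore tends to $0$ with $r$. So we can choose $r_j\in\,]0,\vep[$ such that
$$\sum_{z\in R_j\setminus F_g}\vfi(B(z,r_j)\cap\dom g)\le2^{-j}\vep\qquad\text{for every }g\in\cG .$$
Let $U$ be the union of the balls $B(z,r_j)$, for all $j$ and all $z\in R_j$, and put $K=X\setminus U$. Then $K$ is compact and disjoint from $F$, so $\vfi(K)<\infty$.

Take $g\in\cG$, $z\in R_j$ and $x\in B(z,r_j)\cap\dom g$. If $z\in F_g$, then $gz\in R_j$ and $gx\in B(gz,r_j)\subseteq U$. It follows that
$$\vfi(\{x\in\dom g\mid x\in U,\ gx\notin U\})\le\vep .$$
The set $\{x\in\dom g\mid x\notin U,\ gx\in U\}$ is congruent to the corresponding set for $g^{-1}$. Hence $\vfi(\partial_gK)\le2\vep$.

We now let $\cG$ increase and $\vep$ decrease to $0$. The set $K=K_{\cG,\vep}$ contains every point at distance at least $\vep$ from $F$. So $\vfi(A\cap K_{\cG,\vep})$ tends to $\vfi(A\setminus F)=\vfi(A)$ for every Borel set $A$. In particular, $\vfi(K_{\cG,\vep})$ is eventually bounded away from $0$. A tail of this net has all the required properties.
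\end{demo}

\begin{theorem}\label{thm.pos}
If $X$ has a non-zero invariant weight with a countable singular set, then $X$ has an invariant mean.
\end{theorem}
\begin{demo}
All singletons are congruent, so they have the same weight. If this weight is $0$, we combine proposition \ref{prop.trunc} and result \ref{res.mean}.

Otherwise, every non-isolated point is singular, so $X$ is countable. For $\cG$ as above and a non-empty finite set $C\subseteq X$, let $K_{\cG,C}$ be the union of the $\cG$-orbits which meet $C$. It is finite by proposition \ref{prop.app}, and $\partial_gK_{\cG,C}$ is empty for $g\in\cG$. These sets form an asymptotically invariant truncating net for the counting measure, so result \ref{res.mean} applies again.
\end{demo}

The case of a countable space is the theorem of \cite{DO}.

\section{A shrinking sequence of truncations.}\label{sec2}

We now prepare a space on which the method of section \ref{sec1} must fail. For this we need sets of rapidly growing weight which become small in diameter, and each of which can be rebuilt from copies of a bounded number of parts of the previous one.

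\medskip

In this section and the next, we fix integers $b\ge2$, $L\ge1$ and $M\ge0$. For question (a), only the values $b=2$, $L=2$, $M=0$ are needed.

\begin{notation}
Put $\Om=\{0,\ldots,b-1\}^{\N}$. For distinct $y,y'\in\Om$, let $\rho(y,y')=2^{-i}$, where $i$ is the first index such that $y_i\ne y'_i$. For $S\subseteq\N$, define
$$\Om_S=\{\,y\in\Om\mid y_i=0\text{ for every }i\notin S\,\}.$$
The set of even numbers in $\N$ is denoted by $T$.
\end{notation}

With $\rho(y,y)=0$, each $\Om_S$ is a compact ultrametric space. Its diameter is $2^{-\min S}$ if $S$ is not empty.

\begin{result}\label{res.tile}
Let $S\subseteq S'\subseteq\N$ and suppose that $S'\setminus S$ has $l$ elements. Prescribing the coordinates in $S'\setminus S$ partitions $\Om_{S'}$ into $b^l$ open and closed subsets. Each of them is mapped isometrically onto $\Om_S$ by setting these coordinates equal to $0$.
\end{result}

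Indeed, a coordinate in which two points agree has no influence on their distance.

\begin{definition}
Put $S_0=T\cup\{1,3,\ldots,2M-1\}$, so $S_0=T$ if $M=0$. Given $S_j$, let $s_j$ be its smallest element, and let $N_j$ consist of the $L$ smallest odd numbers which exceed $s_j$ and do not belong to $S_j$. We define
$$S_{j+1}=(S_j\setminus\{s_j\})\cup N_j\ ,\qquad Y_j=\Om_{S_j}\ ,\qquad Z_j=\Om_{S_j\setminus\{s_j\}}\ .$$
\end{definition}

Every $S_j$ differs from $T$ by a finite set, so the recursion never stops. The numbers $s_j$ are strictly increasing, which gives $s_j\ge j$. Together with result \ref{res.tile}, this yields the following facts.

\begin{result}\label{res.Y}
For every $j\in\N$:
\begin{enumerate}
\item $\diam Y_j\le2^{-j}$.
\item The coordinate $s_j$ partitions $Y_j$ into $b$ congruent copies of $Z_j$.
\item The coordinates in $N_j$ partition $Y_{j+1}$ into $b^L$ congruent copies of $Z_j$.
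\end{enumerate}
\end{result}

\begin{remark}\rm
Write $\Om=\Om_T\times\Om_{\N\setminus T}$. Let $\psi$ be the tensor product of the uniform product probability measure on the first factor and the counting measure of the finitely supported sequences in the second. This weight is unbounded. Its truncation to $\Om_S$ is bounded whenever $S$ differs from $T$ by a finite set, and has mass $b^{|S\setminus T|-|T\setminus S|}$.

So the mass depends on how many coordinates are free, whereas the diameter only depends on the first free one. This is why we can have $\psi(Y_j)=b^{M+j(L-1)}$ and $\diam Y_j\to0$ at the same time.
\end{remark}

\section{Attaching the truncations to the adding machine.}\label{sec3}

Our next task is to place the sets $Y_j$ in one compact space, in such a way that finitely many congruences carry out the passage from $Y_j$ to $Y_{j+1}$ for all $j$ simultaneously.

\medskip

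Let $D=\varprojlim\Z/b^k\Z$ be the group of $b$-adic integers. For $z\ne0$ we put $\|z\|=4^{-k}$, where $k$ is the largest integer such that $z\in b^kD$, and we put $\|0\|=0$. Then $D$ is a compact ultrametric space for the distance $\|z-z'\|$. Writing the $k$-th digit of $z$ in the coordinate $2k$, we see that
\begin{equation}\label{eq.D}
D\text{ is congruent to }\Om_T .
\end{equation}

\begin{notation}
Put $p_{-1}=0$ and $p_k=(b+1)\,b^k$ for $k\in\N$. We use the following objects.
\begin{itemize}
\item For $j\in\N$, the number $h_j=4^{-k}$, where $k\in\N$ is determined by $p_{k-1}\le j<p_k$.
\item The sets $J=\{p_k-1\mid k\in\N\}$ and $I=\N\setminus J$.
\item For distinct $j,j'\in\N$, the number $\delta(j,j')=\max(\,\|j-j'\|,\,h_j,\,h_{j'})$.
\end{itemize}
\end{notation}

The set $Y_j$ will be placed at height $h_j$ above the point $j\in D$. The height drops only when $j\in J$. These indices are so far apart in $D$ that their mutual distances do not register the drop.

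\begin{lemma}\label{lem.shift}
\begin{enumerate}
\item The sequence $(h_j)$ decreases to $0$, and $\diam Y_j\le h_j$ for every $j$.
\item If two distinct numbers $j,j'$ both belong to $I$ or both belong to $J$, then $\delta(j+1,j'+1)=\delta(j,j')$.
\end{enumerate}
\end{lemma}
\begin{demo}
\begin{enumerate}
\item The first statement is clear. We have $p_{k-1}\ge3\cdot2^{k-1}\ge2k$ for $k\ge1$, and $p_{-1}=0$. So $h_j=4^{-k}$ implies that $j\ge2k$, and then $\diam Y_j\le2^{-j}\le h_j$.

\item If $j,j'\in I$, then $h_{j+1}=h_j$ and $h_{j'+1}=h_{j'}$, and the equality follows.

Now let $j=p_k-1$ and $j'=p_l-1$ with $k<l$. Then
$$j'-j=b^k\,(b+1)(b^{l-k}-1),$$
and $(b+1)(b^{l-k}-1)$ equals $-1$ modulo $b$. Hence $\|j-j'\|=4^{-k}$. The numbers $h_j$, $h_{j+1}$, $h_{j'}$, $h_{j'+1}$ are all at most $4^{-k}$. So both sides of the equality are $4^{-k}$.
\end{enumerate}
\end{demo}

\begin{definition}\label{def.X}
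Let $X$ be the disjoint union of $D$ and the sets $X_j=\{j\}\times Y_j$ $(j\in\N)$, which we call the blocks. We define a symmetric function $d$ on $X\times X$ by
\begin{align*}
d(z,z')&=\|z-z'\| , & d((j,y),(j,y'))&=\rho(y,y') ,\\
d(z,(j,y))&=\max(\|z-j\|,h_j) , & d((j,y),(j',y'))&=\delta(j,j') ,
\end{align*}
where $z,z'\in D$ and $j\ne j'$.
\end{definition}

\begin{lemma}\label{lem.X}
\begin{enumerate}
\item The function $d$ is an ultrametric bounded by $1$. The blocks are open and closed, and $D$ is closed.
\item Let $K_j$ be a closed subset of $X_j$ for every $j$. Then $D\cup\bigcup_jK_j$ is compact. In particular, $X$ is compact.
\end{enumerate}
\end{lemma}
\begin{demo}
\begin{enumerate}
\item Clearly $d\le1$, and $d$ vanishes exactly on the diagonal. Put $\pi(z)=z$ and $h(z)=0$ for $z\in D$. Put $\pi(x)=j$ and $h(x)=h_j$ for $x\in X_j$. Unless $x$ and $x'$ lie in a common block, we have
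$$d(x,x')=\max(\,\|\pi(x)-\pi(x')\|,\,h(x),\,h(x')\,).$$
This formula gives the ultrametric inequality for three points no two of which lie in a common block. For three points of one block, it follows from the same inequality for $\rho$. Finally, if $x,x'\in X_j$ and $x''\notin X_j$, then lemma \ref{lem.shift} gives
$$d(x,x'')=d(x',x'')\ge h_j\ge d(x,x'),$$
so the inequality holds for these three points in any order.

Each block $X_j$ has distance at least $h_j$ from its complement. This proves the remaining statements.

\item Take a sequence in $D\cup\bigcup_jK_j$. If infinitely many terms lie in $D$, or in one $K_j$, it has a convergent subsequence there. Otherwise it has a subsequence $(j_r,y_r)$ such that $j_r\to\infty$ in $\N$ and $(j_r)$ converges in $D$ to a point $z$. Then $d(z,(j_r,y_r))=\max(\|z-j_r\|,h_{j_r})\to0$.
\end{enumerate}
\end{demo}

\begin{notation}
For $H\in\{I,J\}$, $a\in\{0,\ldots,b-1\}$ and $w\in\{0,\ldots,b-1\}^L$, we put
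\begin{align*}
P_{H,a}&=\{\,(j,y)\mid j\in H,\ y\in Y_j,\ y_{s_j}=a\,\},\\
Q_{H,w}&=\{\,(j+1,y)\mid j\in H,\ y\in Y_{j+1},\ y|_{N_j}=w\,\}.
\end{align*}
Here the coordinates in $N_j$ are read in increasing order.
\end{notation}

\begin{proposition}\label{prop.main}
The sets $P_{H,a}$ and $Q_{H,w}$ are open, and we have two partitions
$$X\;=\;D\sqcup\bigsqcup_{H,a}P_{H,a}\;=\;D\sqcup X_0\sqcup\bigsqcup_{H,w}Q_{H,w}\ .$$
For a fixed $H$, the $b$ sets $P_{H,a}$ and the $b^L$ sets $Q_{H,w}$ are all congruent to each other.
\end{proposition}
\begin{demo}
Each of these sets is a union of open subsets of blocks. The two partitions come from result \ref{res.Y}.

Notice that $P_{H,0}=\bigcup_{j\in H}\{j\}\times Z_j$. We map $P_{H,a}$ bijectively onto this set by replacing the coordinate $y_{s_j}$ of $(j,y)$ by $0$. Distances inside a block are preserved by result \ref{res.tile}. Distances between different blocks depend only on the indices, which do not change.

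We map $Q_{H,w}$ bijectively onto $P_{H,0}$ by sending $(j+1,y)$ to $(j,y')$, where $y'$ is obtained from $y$ by replacing the coordinates in $N_j$ by $0$. Distances inside a block are again preserved by result \ref{res.tile}. For points in different blocks, the distance $\delta(j+1,j'+1)$ is replaced by $\delta(j,j')$, where $j,j'\in H$. These numbers are equal by lemma \ref{lem.shift}.
\end{demo}

\section{A compact metric space without an invariant mean.}\label{sec4}

In this section, $X$ is the space of definition \ref{def.X} for $b=2$, $L=2$ and $M=0$. It is a compact ultrametric space without isolated points, so it is homeomorphic to the Cantor set.

\begin{theorem}\label{thm.a}
There are partitions
$$X=A_1\sqcup\ldots\sqcup A_5\qquad\text{and}\qquad X=A'_1\sqcup\ldots\sqcup A'_5\sqcup A''_1\sqcup\ldots\sqcup A''_5$$
such that $A_i$, $A'_i$ and $A''_i$ are congruent for every $i$. These sets are compact for $i=1$ and open for $i\ge2$.

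Consequently, $X$ has no invariant mean.
\end{theorem}
\begin{demo}
Because $M=0$, the block $X_0$ is congruent to $\Om_T$, and hence to $D$ by (\ref{eq.D}). Put $A_1=A'_1=D$ and $A''_1=X_0$. For the four remaining triples $(A_i,A'_i,A''_i)$, take
$$(P_{H,a}\,,\ Q_{H,(a,0)}\,,\ Q_{H,(a,1)})\qquad\text{with }H\in\{I,J\},\ a\in\{0,1\}.$$
The first statement now follows from proposition \ref{prop.main}. An invariant mean $\mu$ would satisfy $\mu(X)=2\sum_i\mu(A_i)=2\mu(X)$, which is impossible.
\end{demo}

This does not conflict with Mycielski's theorem, because $D$ is not open. It only shows that his measure is carried by $D$. The counterpart of his theorem for compact sets is false.

\begin{corollary}
No mean on $X$ agrees on all pairs of congruent compact sets.
\end{corollary}
\begin{demo}
Suppose that $\mu$ is such a mean. We have $\mu(X_0)=\mu(D)$, and $\mu(X_{j+1})=2\mu(X_j)$ by result \ref{res.Y}. So $2^j\mu(D)\le1$ for every $j$, which forces $\mu(D)=0$.

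By lemma \ref{lem.X}, every piece in theorem \ref{thm.a} differs from its closure by a subset of $D$. Congruent sets have congruent closures. Hence $\mu(A_i)=\mu(A'_i)=\mu(A''_i)$ for every $i$, and we reach the same contradiction as before.
\end{demo}

Next we check that the countability assumption in theorem \ref{thm.pos} cannot be omitted.

\begin{result}
The Hausdorff measure $\vfi$ of dimension $\frac12$ is a non-zero $\sigma$-finite invariant weight on $X$. Its singular set is the Cantor set $D$, and $\vfi(D)=1$.
\end{result}
\begin{demo}
Hausdorff measures are invariant. The group $D$ is covered by $2^k$ cosets of diameter $4^{-k}$, so $\vfi(D)\le1$. A subset of $D$ of diameter $4^{-k}$ lies in a coset of Haar measure $2^{-k}$, so $\vfi(D)\ge1$.

As in the previous proof, we get $\vfi(X_j)=2^j$. So $\vfi$ is $\sigma$-finite and the blocks contain no singular points. A ball around a point of $D$ contains infinitely many blocks, so that point is singular.
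\end{demo}

Ultrametric spaces are known to embed in Hilbert space \cite{TV}. We include the short construction, since it also gives a connected counterexample.

\begin{corollary}
The space $X$ can be placed isometrically on a sphere around $0$ in real separable Hilbert space, in such a way that all its congruences extend to orthogonal operators. The cone $\Gamma=\{tx\mid x\in X,\ 0\le t\le1\}$ is then a star-shaped compact set without an invariant mean.
\end{corollary}
\begin{demo}
Take orthonormal vectors $e_{i,B}$, indexed by $i\in\N$ and the open balls $B$ of radius $2^{-i}$ in $X$, whose closed span has infinite codimension. Put
$$\Phi(x)=\sqrt{3/8}\ \sum_{i\in\N}2^{-i}\,e_{i,B(x,2^{-i})}\ .$$
Then $\Phi(x)$ has norm $2^{-1/2}$. Two distinct points have distance $2^{-l}$ for some $l\in\N$, and their balls of radius $2^{-i}$ differ exactly when $i\ge l$. The squared distance of their images is therefore $\frac34\sum_{i\ge l}4^{-i}=4^{-l}$. So $\Phi$ is isometric.

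A congruence between subsets of $\Phi(X)$ preserves inner products. It extends to a linear isometry between the closed spans, and then to an orthogonal operator because both spans have infinite codimension.

Taking cones without apex over the pieces of theorem \ref{thm.a}, we see that an invariant mean on $\Gamma$ would vanish on $\Gamma\setminus\{0\}$. It would vanish on $\{0\}$ as well, since $\Gamma$ contains infinitely many congruent singletons.
\end{demo}

\begin{remark}\rm
The construction uses that one congruence can act independently inside infinitely many blocks. It does not decide question (a) for the special class of compact subsets of finite dimensional Euclidean spaces.
\end{remark}

\section{Sets which are both an $n$-th and an $m$-th part.}\label{sec5}

Question (b) asks for more than a paradoxical decomposition, because each part has to be moved by a single congruence. We achieve this by distributing the pieces over many spaces at mutual distance $1$.

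\medskip

Fix integers $2\le n<m$ and put $\alpha=m/n$. We work with finitely many symbols, each standing for a non-empty metric space, and with the rational vector space which has these symbols as a basis.

\begin{definition}
A move is a pair $(u,v)$ of non-empty sums of symbols, with repetitions allowed, such that:
\begin{enumerate}
\item $u$ has at most $n$ terms and $v$ has at most $m$ terms.
\item Some compact ultrametric space of diameter at most $1$ has two partitions into open or closed sets, whose members are congruent to the terms of $u$ and to the terms of $v$ respectively.
\end{enumerate}
The defect of the move is the vector $v-\alpha u$.
\end{definition}

We will use K\"onig's theorem \cite{Kon}: if all degrees in a finite bipartite multigraph are at most $k$, then its edges can be coloured with $k$ colours so that edges with a common vertex get different colours.

\begin{lemma}\label{lem.konig}
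Suppose that a linear combination of defects of moves vanishes, where the coefficients are non-negative rational numbers, not all zero. Then some compact ultrametric space $E$ has a partition into $n$ sets and a partition into $m$ sets, such that all these sets are locally closed and congruent to each other.
\end{lemma}
\begin{demo}
We may assume that the coefficients are integers divisible by $n$. List each move as many times as its coefficient says, and let $E_1,\ldots,E_t$ be the corresponding compact spaces. The sum of the first components of the listed moves has the form $n(A_1+\ldots+A_q)$, for symbols $A_1,\ldots,A_q$ which need not be distinct. Because the defects add up to $0$, the sum of the second components is $m(A_1+\ldots+A_q)$.

Let $E$ be the disjoint union of $E_1,\ldots,E_t$, and $A$ the disjoint union of $A_1,\ldots,A_q$. In both cases, points of different summands are given distance $1$. Then $E$ is a compact ultrametric space.

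Consider the members of the first partitions of $E_1,\ldots,E_t$. We can label them by $1,\ldots,q$ so that every label is used $n$ times and a set with label $l$ is congruent to $A_l$. Regard each of these sets as an edge which joins its label to the space $E_i$ containing it. In the resulting bipartite multigraph, the labels have degree $n$ and the spaces have degree at most $n$.

Colour the edges with $n$ colours by K\"onig's theorem. Every colour then occurs exactly once at each label, and at most once in each $E_i$. So the union of the sets of one colour is congruent to $A$. It is locally closed, because it meets each $E_i$ in an open or a closed set. This gives a partition of $E$ into $n$ copies of $A$.

The same argument, applied to the second partitions with $m$ colours, gives a partition into $m$ copies of $A$.
\end{demo}

So we need a family of moves in which every symbol is produced exactly $\alpha$ times as often as it is consumed. This is a balanced growth condition of the kind studied by von Neumann \cite{vN}. In our situation it can be solved explicitly.

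\begin{lemma}\label{lem.balance}
The assumption of lemma \ref{lem.konig} can be satisfied.
\end{lemma}
\begin{demo}
Put $b=m-1$ and $\beta=b/\alpha$. Since $m\ge3$, we have $1<\alpha\le m/2<b$, so $\beta>1$. Put $c=\sum_{l=1}^{2b}\alpha^{2b+3-l}$ and choose $L\ge1$ such that $\beta^L\ge c$. Then put
$$\kappa=\alpha-(\alpha-1)\sum_{l=0}^L\beta^l-\alpha^{2b+2}-2\beta^L+c$$
and choose $M\ge1$ such that $\alpha\beta^M+\kappa\ge0$. Let $X$ be the space of definition \ref{def.X} for these values of $b$, $L$ and $M$.

\medskip

Besides $D$, we use the following symbols.
\begin{itemize}
\item $P_I=P_{I,0}$ and $P_J=P_{J,0}$.

\item For $0\le l\le L$, the open set $U_l$ of all points $(j+1,y)$ with $j\in\N$ such that $y$ vanishes in the last $L-l$ coordinates of $N_j$. So $U_L=\bigcup_{j\ge1}X_j$. By proposition \ref{prop.main}, $U_0$ is the disjoint union of a copy of $P_I$ and a copy of $P_J$. For $l\ge1$, prescribing a common value for the $l$-th coordinate of every $N_j$ partitions $U_l$ into $b$ open sets congruent to $U_{l-1}$.

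\item List the $2b$ sets $P_{H,a}$ in some order, and let $H(l)\in\{I,J\}$ be the first index of the $l$-th one. Let $C_l$ be the union of $D$ and the first $l$ of these sets. We identify the symbols $C_0$ and $D$, and write $X$ for $C_{2b}$.

\item For $1\le l\le M$, the space $W_l=\Om_{T\cup\{1,3,\ldots,2l-1\}}$. In view of (\ref{eq.D}), we put $W_0=D$. The block $X_0$ is congruent to $W_M$.
\end{itemize}

The sets $D\cup U_l$, $D\cup P_H$ and $C_l$ are compact by lemma \ref{lem.X}. Together with result \ref{res.tile}, this shows that all pairs in the table below are moves. Notice that $u$ never has more than $2$ terms and $v$ never has more than $b+1=m$ terms.
$$
\begin{array}{c|l|l|l|l}
 & u & v & \text{coefficient} & \text{range}\\ \hline
1 & X & D+W_M+U_L & \alpha & \\
2 & D+U_l & D+b\,U_{l-1} & \beta^{L-l} & 1\le l\le L\\
3 & D+U_0 & D+P_I+P_J & \beta^L & \\
4 & C_{l-1}+P_{H(l)} & C_l & \alpha^{2b+2-l} & 1\le l\le 2b\\
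5 & D+P_H & D+P_H & (\beta^L-c_H)/(\alpha-1) & H\in\{I,J\}\\
6 & W_l & b\,W_{l-1} & \beta^{M-l} & 1\le l\le M\\
7 & D & D & (\alpha\beta^M+\kappa)/(\alpha-1) &
\end{array}
$$
Here $c_H$ is the sum of the numbers $\alpha^{2b+3-l}$ with $H(l)=H$, so $c_I+c_J=c$. The coefficients are rational, and they are non-negative by the choice of $L$ and $M$.

We multiply each defect by its coefficient and sum over each row. The sums in rows 2, 4 and 6 telescope (recall that $b=\alpha\beta$), and we find
$$
\begin{array}{c|l}
1 & \alpha D+\alpha W_M+\alpha U_L-\alpha^2X\\[2pt]
2 & \alpha\beta^LU_0-\alpha U_L-(\alpha-1)\sum_{l=0}^{L-1}\beta^l\,D\\[2pt]
3 & \beta^L(P_I+P_J)-\alpha\beta^LU_0-(\alpha-1)\beta^LD\\[2pt]
4 & \alpha^2X-c_IP_I-c_JP_J-\alpha^{2b+2}D\\[2pt]
5 & -(\beta^L-c_I)P_I-(\beta^L-c_J)P_J-(2\beta^L-c)D\\[2pt]
6 & \alpha\beta^MD-\alpha W_M\\[2pt]
7 & -(\alpha\beta^M+\kappa)D\ .
\end{array}
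$$
The first five rows add up to $\alpha W_M+\kappa D$. The last two add up to the opposite vector.
\end{demo}

\begin{theorem}\label{thm.b}
For integers $1\le n<m$, the following statements are equivalent.
\begin{enumerate}
\item There is a Borel set which is both an $n$-th and an $m$-th part of a non-empty compact metric space.
\item $n\ge2$.
\end{enumerate}
In that case, the space can be taken ultrametric and all the parts locally closed.
\end{theorem}
\begin{demo}
If $n\ge2$, we combine lemmas \ref{lem.konig} and \ref{lem.balance}.

If the first statement held for $n=1$, there would be a compact metric space $E$ with an isometry $g$ onto a proper subset. For $x\notin gE$, the points $x,gx,g^2x,\ldots$ would have mutual distances at least $d(x,gE)>0$. This contradicts the compactness of $E$.
\end{demo}

\begin{remark}\rm
One might read question (b) as requiring that the two partitions share a member. This can happen too. Take two copies of $E$ at distance $1$. Divide the first one into $n$ parts, and the second one into either $n$ or $m$ parts. We get partitions into $2n$ and into $n+m$ congruent sets, with $n$ members in common.
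\end{remark}

\section{Appendix : Orbits in a countable compact space.}

We still owe the fact about countable spaces which was used in section \ref{sec1}. It can be regarded as a combinatorial form of the theorem of Davies and Ostaszewski \cite{DO}.

\medskip

Let $Z$ be a compact metric space and $\cG$ a finite set of partial isometries of $Z$, closed under inverses. In the graph defined by $\cG$, every point has finitely many neighbours. A subset of $Z$ is given the induced graph, and the words `connected' and `component' refer to this graph. We call a subset \emph{large} if it is non-empty and closed and all its components are infinite.

\begin{lemma}\label{lem.app}
If $C\subseteq Z$ is infinite and connected, then the set $\Lambda$ of its accumulation points is large.
\end{lemma}
\begin{demo}
The set $\Lambda$ is non-empty and closed. Suppose that it has a finite component $R$. For $g\in\cG$, put $C_g=\{x\in C\cap\dom g\mid gx\in C\}$. Because $R$ and $\cG$ are finite, there is a number $r>0$ with two properties.
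\begin{itemize}
\item Distinct points of $R$ have distance greater than $2r$.
\item If $z\in R$ is not an accumulation point of $C_g$, then $C_g\cap B(z,r)\subseteq\{z\}$.
\end{itemize}
Take $x\in C_g$ with $0<d(x,R)<r$, and let $z$ be the point of $R$ nearest to $x$. By the second property, $z$ is an accumulation point of $C_g$. So $z\in\dom g$ and $gz\in\Lambda$. As $R$ is a component of $\Lambda$, we get $gz\in R$. The first property now gives
$$d(gx,R)=d(gx,gz)=d(x,R).$$

Since $R\subseteq\Lambda$, there is a point $x\in C$ with $0<d(x,R)<r$. The connectedness of $C$ implies that $d(\,\cdot\,,R)$ has this same positive value everywhere on $C$. But then $C$ cannot accumulate at $R$, a contradiction.
\end{demo}

\begin{proposition}\label{prop.app}
If $Z$ is countable, then every $\cG$-orbit is finite.
\end{proposition}
\begin{demo}
Suppose that there is an infinite orbit. Then large sets exist by lemma \ref{lem.app}.

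The intersection $W$ of a chain of large sets is large. Indeed, it is closed and non-empty by compactness. If it had a finite component $R$, the finitely many neighbours of $R$ outside $R$ would lie outside $W$, and hence outside a single member of the chain. Then $R$ would be a finite component of that member.

By Zorn's lemma, there is a minimal large set $W$. The accumulation points of any component of $W$ form a large subset of $W$, which must equal $W$. So $W$ is a non-empty compact metric space without isolated points. Such a space is uncountable, contrary to our assumption.
\end{demo}

\begin{thebibliography}{99}

\bibitem{BB} C. Bandt and G. Baraki, Metrically invariant measures on locally homogeneous spaces and hyperspaces. {\it Pacific J. Math.} {\bf 121} (1986), 13--28.

\bibitem{DO} R. O. Davies and A. J. Ostaszewski, Denumerable compact metric spaces admit isometry-invariant finitely additive measures. {\it Mathematika} {\bf 26} (1979), 184--186.

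\bibitem{DF} R. Dougherty and M. Foreman, Banach--Tarski decompositions using sets with the property of Baire. {\it J. Amer. Math. Soc.} {\bf 7} (1994), 75--124.

\bibitem{Fol} E. F\o lner, On groups with full Banach mean value. {\it Math. Scand.} {\bf 3} (1955), 243--254.

\bibitem{Ish} Y. Ishiki, The topology of Gromov--Hausdorff space. Preprint (2026), arXiv:2609.09639.

\bibitem{Kon} D. K\"onig, \"Uber Graphen und ihre Anwendung auf Determinantentheorie und Mengenlehre. {\it Math. Ann.} {\bf 77} (1916), 453--465.

\bibitem{Kus} J. Kustermans, Regular C$^*$-valued weights. Preprint, arXiv (March 1997).

\bibitem{Scot} R. D. Mauldin (ed.), {\it The Scottish Book}, second edition. Birkh\"auser (2015).

\bibitem{Myc} J. Mycielski, Remarks on invariant measures in metric spaces. {\it Colloq. Math.} {\bf 32} (1974), 105--112.

\bibitem{vN} J. von Neumann, A model of general economic equilibrium. {\it Rev. Econom. Stud.} {\bf 13} (1945), 1--9.

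\bibitem{TV} A. F. Timan and I. A. Vestfrid, Any separable ultrametric space can be isometrically imbedded in $l_2$. {\it Funct. Anal. Appl.} {\bf 17} (1983), 70--71.

\bibitem{TW} G. Tomkowicz and S. Wagon, {\it The Banach--Tarski Paradox}, second edition. Cambridge University Press (2016).

\end{thebibliography}

\end{document}
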